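\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\e{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Finitely many vortices in the plane are Turing complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Can an ideal fluid compute if the only thing we may design is a finite initial configuration? The known fluid computers rely on a tailored metric, on an external force, or on a velocity field with no finite description. We prove that the classical Helmholtz--Kirchhoff system of point vortices in the Euclidean plane is Turing complete. The number of vortices is fixed, their circulations are algebraic numbers, and each input is encoded by a relatively open subset of one energy level, cut out by a box with rational vertices. In particular, it is undecidable whether the vortices converge to a given self-similar motion. The result passes to smooth solutions of the unforced Euler equations, with the points replaced by blobs of vorticity of arbitrary shape.
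\end{abstract}

\maketitle

\section{Introduction}

The laws of ideal fluids leave an engineer one freedom, the initial state. Moore~\cite{Mo} asked whether hydrodynamics can carry out computations. Tao~\cite{Tao} made the question more demanding: he imagined a machine assembled from finitely many parts, all made of fluid, which tolerates noise and runs on its own through infinitely many scales.

Cardona, Miranda, Peralta-Salas and Presas~\cite{CMPP} answered Moore's question with a steady Euler flow on a three-sphere whose Riemannian metric is adapted to a universal Turing machine. Adapted metrics also give time-dependent Turing complete Euler flows in high dimension~\cite{CMP1} and steady Navier--Stokes flows~\cite{DGMP}. In flat space there is a Turing complete Beltrami field~\cite{CMP2}, which is built from the runs of the machine and, as its authors point out, has no explicit finite description. There are also forced viscous flows in which the machine is written into the force~\cite{OAI}. Outside hydrodynamics the picture is similar: one designs the walls of a billiard~\cite{MR}, a real parameter and an observer~\cite{RY}, or the coefficients of a polynomial vector field~\cite{GCB,Ko,SLL}. For particles with Coulomb interaction there are complexity lower bounds~\cite{RT}. We know of no earlier proof of undecidability for finitely many particles moving in free space under a classical force law, with finitely described data.

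Finite description matters. A real number or a smooth function can store every future step of a computation, and then even the shift map appears to compute; this trap is discussed in~\cite[Section 5]{CMPP}.

We show that the planar $N$-vortex problem, one of the oldest models of fluid motion, is a computer in the strict sense. There are an integer $N$, algebraic circulations and an algebraic, self-similarly expanding configuration with the following property (Theorem~\ref{thm:main}). From a Turing machine and an input one computes a rational box of initial positions. \emph{Every} motion that starts in the box with the energy of the reference configuration carries out the computation step by step. It converges to the reference shape if the machine runs forever, and it departs from that shape by a fixed amount if the machine halts. Theorem~\ref{thm:euler} gives the corresponding statement for the Euler equations in the plane. There the vortices are blobs whose shapes are arbitrary and carry no information about the computation.

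In a frame that expands with the vortices, the conservative dynamics acquires friction, and this allows errors to be corrected. Approximating a computer would only give a bounded memory. To obtain an unbounded one we prescribe \emph{exactly} a finite jet of the equations at a degenerate self-similar solution, and we let the computation take place while the solution is being approached. The terms we do not control then fade faster than the memory grows. Since only a finite jet is prescribed, the data can be chosen algebraic.

Several ingredients are borrowed. Realizing jets on center manifolds is a method of Pol\'a\v{c}ik for parabolic equations~\cite{Po}. The spectrum of the Hermite configuration goes back to Calogero~\cite{Ca}. The two-phase clock of Section~\ref{S:poly} is Branicky's~\cite{Br}, see also~\cite{GCB}, and homogeneous vector fields are used to encode undecidable problems in~\cite{Ko,SLL}. The passage to the Euler equations adapts the corrected moments that Zbarsky~\cite{Zb} introduced for three vortices, building on~\cite{ISG}.

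\section{Euler equations and point vortices}

Identify the plane with $\C$, and let $\omega$ be the vorticity divided by $2\pi$. The Euler equations are
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u(z)=i\int\frac{\omega(z')}{\bar z-\bar z'}\,dA(z').
\end{equation}
By Yudovich's theory~\cite{MP}, a bounded compactly supported datum has a unique global solution, which is smooth if the datum is. Its flow map depends continuously on the datum, and $\iint\log|z-z'|\,\omega(z)\omega(z')$ is conserved.

Point vortices with real circulations $\Gamma_1,\dots,\Gamma_N$ move according to
\begin{equation}\label{pv}
\dot z_j=V_j(z):=i\sum_{k\neq j}\frac{\Gamma_k}{\bar z_j-\bar z_k},
\end{equation}
and conserve the energy $H=\sum_{j<k}\Gamma_j\Gamma_k\log|z_j-z_k|$. Put $h=(z_2-z_1)/2$ and $\zeta_j=(z_j-z_1)/h-1$, so that $\zeta_1=-1$ and $\zeta_2=1$. We call $\zeta=(\zeta_3,\dots,\zeta_N)$ the \emph{shape}. In the time $s$ given by $ds=dt/|h|^2$, the equations become
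\begin{equation}\label{shape}
\zeta_j'=V_j-\tfrac12(V_1+V_2)-c\,\zeta_j,\qquad h'=ch,\qquad c:=\tfrac12(V_2-V_1),
\end{equation}
with all $V_j$ evaluated at $\zeta$. In particular $d|h|^2/dt=2\re c$. The circulations are \emph{balanced} if $\sum_{j<k}\Gamma_j\Gamma_k=0$, and then $H$ depends only on the shape.

\begin{defi}
A \emph{spiral} consists of nonzero balanced circulations and an equilibrium shape $\zeta^*$ with $\re c(\zeta^*)>0$ and $dH(\zeta^*)\ne0$. Its \emph{level field} is the restriction of the shape equation to $\{H=H(\zeta^*)\}$ near $\zeta^*$. The spiral is \emph{stable} if the linearized level field is Hurwitz, that is, if all its eigenvalues have negative real part.
\end{defi}

A spiral describes a self-similar motion whose size grows like $\sqrt t$. We write $c(\zeta^*)=a+i\Omega$. Throughout, a \emph{family} is a continuous family indexed by a parameter $\lambda$ in a compact ball.

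\section{Viewing weak vortices from an expanding frame}

Add to a spiral a particle of zero circulation. A \emph{rest point} is a position at which this particle is stationary in shape coordinates. The velocity induced by the vortices is antiholomorphic, so the linearization at a rest point has the form $\xi'=-(a+i\Omega)\xi+S\bar\xi$.

Suppose that $\Omega>0$ and $a<|S|<|a+i\Omega|$. After a rotation of $\xi=x+iy$ we have $S=a+ib$, where $b$ is either square root of $|S|^2-a^2$. Dividing the vector field by $\Omega-b>0$ gives the damped oscillator
\[
\dot x=(M-1)y,\quad \dot y=-x-\nu y,\qquad M=\frac{2\Omega}{\Omega-b}>1,\quad \nu=\frac{2a}{\Omega-b}>0.
\]
We call such a rest point a \emph{trap} of \emph{capacity} $M$. Changing the sign of $b$ shows that it is also a trap of capacity $M/(M-1)$. The model for weak vortices $w_j=x_j+iy_j$ in a trap is
\begin{equation}\label{trap}
\dot w_j=(M-1)y_j-i(x_j+\nu y_j)+i\sum_{k\ne j}\frac{\Gamma_k}{\bar w_j-\bar w_k}.
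\end{equation}

\begin{lemma}\label{lem:graft}
Consider a trap of a stable spiral and a family $X_\lambda$ of systems~\eqref{trap} for this trap, with nonzero circulations and with a family of nondegenerate equilibria. There are families of spirals whose level fields, in suitable coordinates, converge smoothly and uniformly in $\lambda$ to
\[
\xi'=B\xi,\qquad w'=(\Omega-b)X_\lambda(w)+C\xi,
\]
where $B$ is Hurwitz. Nondegenerate rest points of $X_\lambda$ persist, and their linearizations converge, up to the factor $\Omega-b$.
\end{lemma}

\begin{proof}
Let $p$ be the trap and $e^{i\theta}$ the rotation used above. Place new vortices at $p+\e e^{i\theta}w_j$, with circulations $\e^2(\Omega-b)\Gamma_j$. Restore the balance by changing the first old circulation by $O(\e^2)$. This is possible because the other old circulations have nonzero sum, by the balance condition $(\sum\Gamma_j)^2=\sum\Gamma_j^2$.

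Write the old shape as $\zeta^*+\e\xi$. In the variables $(\xi,w)$, equation~\eqref{shape} extends analytically to $\e=0$. Subtract from $H$ a constant depending on $\e$ and $\lambda$, and divide by $\e$; the result tends to $dH(\zeta^*)\xi$. On its zero level the limiting field is the stated one, $B$ being the linearized level field of the old spiral. The equilibria persist by the implicit function theorem. For rest points, include one more vortex of zero circulation.
\end{proof}

A \emph{line} is an equilibrium of~\eqref{trap} with real positions $x_j$ and positive circulations. This means that $x_j=\sum_{k\neq j}\Gamma_k/(x_j-x_k)$, a condition independent of $M$ and $\nu$. Define
\[
(Av)_j=v_j+\sum_{k\ne j}\Gamma_k\frac{v_j-v_k}{(x_j-x_k)^2},\qquad f(x)=x-\sum_k\frac{\Gamma_k}{x-x_k}.
\]
The matrix $A$ is self-adjoint for $\langle v,v'\rangle=\sum\Gamma_jv_jv_j'$. It satisfies $A\geq1$, $A1=1$ and $Ax=2x$, where we identify a function with its vector of values at the $x_j$. Since $A$ is invertible, lines depend analytically on their circulations. The linearization of~\eqref{trap} at a real equilibrium is
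\begin{equation}\label{lin}
\dot x=(M-A)y,\qquad \dot y=-Ax-\nu y,
\end{equation}
and for a line it is Hurwitz if $A<M$. A zero $p$ of $f$ is a rest point. We call $f'(p)>1$ its \emph{stiffness}. If $f'(p)<M$, the linearization at $p$ is that of a trap of capacity $M/f'(p)$.

Lines can be \emph{grafted} onto one another. Let $p$ be a zero of stiffness $\varsigma$, and let $(x'_i,\Gamma'_i)$ be a second line, with matrix $A'$. Add vortices at $p+\e x_i'$ with circulations $\e^2\varsigma\Gamma_i'$. The equilibrium equations in the variables $(x,x')$ are analytic and nondegenerate at $\e=0$, so a small adjustment of the positions gives a line. As $\e\to0$, its matrix tends to a block triangular one with diagonal blocks $A$ and $\varsigma A'$. The old zeros other than $p$ persist. The zeros of the second line reappear near $p$, with stiffness multiplied by $\varsigma$ in the limit.

Two examples will be used repeatedly. A single unit vortex has $A=1$ and two zeros of stiffness $2$. The \emph{pair} with circulations $1-\theta,\theta$ at the points $-\theta,1-\theta$ has eigenvalues $1,2$. For $u\in(0,1)\cup(1,2)$, direct substitution shows that $u-\theta$ is a zero of this pair when
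\begin{equation}\label{pair}
\theta=\frac{(u^2-1)(u-1)}{u^2-u+1}\in(0,1),\qquad\text{and then}\qquad f'(u-\theta)=1+\frac{3}{u^2-u+1}.
\end{equation}

\begin{prop}\label{prop:host}
Every sufficiently large $M$ is the capacity of a trap of some stable spiral.
\end{prop}

\begin{proof}
Start from the classical triple with circulations $(2,2,-1)$, see~\cite{Ar}. With $\zeta=\zeta_3$,
\[
\zeta'=\frac{i\bar\zeta(3-|\zeta|^2)}{\bar\zeta^2-1},\qquad c=\frac{i\bar\zeta^2}{\bar\zeta^2-1},\qquad H=\text{const}-2\log|\zeta^2-1|.
\]
The points $\zeta=\sqrt3e^{i\phi}$ are equilibria, and $(|\zeta|^2)'=2(3-|\zeta|^2)\re c$. For $\phi$ slightly larger than $\pi/2$ we have $a>0$, and $H$ has nonzero derivative along the circle. So these are stable spirals, with eigenvalue $-2a$.

At $\phi=\pi/2$ we have $c=3i/4$, and $iy$ is a rest point if
\[
\frac{3y+\sqrt3}{4}-\frac{4y}{1+y^2}+\frac1{y-\sqrt3}=0.
\]
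The left side changes sign on $[-9/4,-11/5]$. On this interval
\[
|S|=\frac{4(y^2-1)}{(1+y^2)^2}-\frac1{(y-\sqrt3)^2}\in(0.377,\,0.388),
\]
because the two terms lie in $(0.442,0.451)$ and $(0.063,0.065)$. Hence $2\Omega/(\Omega-|S|)\in(4,5)$. For $\phi$ slightly larger than $\pi/2$ we obtain a trap of capacity $M_0\in(4,5)$.

Insert a pair in this trap, using Lemma~\ref{lem:graft}. The new spiral is stable because $2<M_0$. As $u$ runs over $(1/2,1)$, the stiffness $\varsigma$ in~\eqref{pair} runs over $(4,5)$. For $\varsigma<M_0$ we get a trap whose capacities tend to $M_0/\varsigma$ and $M_0/(M_0-\varsigma)$ as $\e\to0$. The latter diverges as $\varsigma\uparrow M_0$. Given a large $M$, the intermediate value theorem in $u$, for small fixed $\e$, gives exactly the capacity $M$.
\end{proof}

\section{An excursion to the logarithmic gas on a line}

This section is devoted to the following exact realization theorem. On the energy level of a spiral we use the \emph{affine chart} obtained by dropping one real coordinate of $\zeta$ along which $H$ has nonzero derivative. We call it the \emph{last} coordinate.

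\begin{theorem}\label{thm:jet}
Let $P_1,\dots,P_k\in\mathbb Q[I_1,\dots,I_k]$ be homogeneous of degree $d\ge1$. There are a spiral with algebraic circulations and shape, and local coordinates $(Z,W)\in\C^k\times\R^{2N-5-2k}$ centered at $\zeta^*$, in which the level field is
\begin{equation}\label{nf}
\begin{aligned}
Z_j'&=Z_j\big(\tfrac12P_j(I)+i\Omega_j(I)\big)+O(|W|+|Z|^{2d+2}),\\
W'&=BW+O(|W|^2+|W||Z|+|Z|^{2d+2}).
\end{aligned}
\end{equation}
Here $I_j=|Z_j|^2$, the $\Omega_j$ are real polynomials and $B$ is Hurwitz. The coordinates are polynomials with algebraic coefficients in the affine chart.
\end{theorem}

The proof has four steps. We first build lines that transmit a prescribed interaction between $n$ points. Weak vortices of both signs at these points then follow gradient flows for indefinite metrics. We show that any polynomial potential can occur, and finally we choose one whose normal form is~\eqref{nf}.

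\medskip\noindent\textbf{Step 1: Prescribing an interaction.}
For a line with $A<M$, let $e_x$ be the vector with entries $(x-x_j)^{-2}$, and set
\[
K(x,x')=-\frac1{(x-x')^2}+\langle e_x,(M-A)^{-1}e_{x'}\rangle .
\]
Distinct zeros $p_1,\dots,p_n$ are called \emph{critical} if $f'(p_j)=M$ for all $j$, and the map from the circulations to $(f'(p_j))_j$ is a submersion.

\begin{lemma}\label{lem:hermite}
Consider the line of $J\geq4$ vortices with circulations $1+\delta_j$, with $\delta$ small. Its largest eigenvalue $\alpha$ is simple. Let $v$ be the eigenvector with last entry $1$, and put $\mu_l=\langle v,x^l\rangle$. Then $\delta\mapsto(\alpha,\mu_2,\dots,\mu_{J-2})$ is a submersion at $\delta=0$, where its value is $(J,0,\dots,0)$.
\end{lemma}

\begin{proof}
The line exists, as the minimum of $\frac12\sum\Gamma_jx_j^2-\sum_{j<l}\Gamma_j\Gamma_l\log|x_j-x_l|$ over ordered configurations. For a polynomial $\varphi$, the equilibrium equations give
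\[
(A\varphi)_j=(\mathcal T\varphi)(x_j)+\tfrac12\delta_j\varphi''(x_j),\qquad
\mathcal T\varphi=\varphi+x\varphi'+\tfrac12\varphi''-\sum_l\Gamma_l\,\varphi[x,x,x_l],
\]
where the brackets denote a divided difference. The operator $\mathcal T$ is triangular, so it has a monic eigenpolynomial $\varphi_l$ of each degree $l$, with eigenvalue $l+1$.

At $\delta=0$ the eigenvalues of $A$ are therefore $1,\dots,J$. The top eigenvector is orthogonal to all polynomials of degree at most $J-2$, which forces all its entries to be nonzero. For general $\delta$, self-adjointness gives
\[
(\alpha-l-1)\langle v,\varphi_l\rangle=\tfrac12\sum_j\Gamma_jv_j\varphi_l''(x_j)\,\delta_j .
\]
At $\delta=0$, the differentials of $\langle v,\varphi_l\rangle$ for $2\le l\le J-2$, and that of $\alpha$ (take $l=J-1$), are thus nonzero multiples of the forms $\sum_j v_j\varphi_l''(x_j)\,d\delta_j$. These forms are independent, because the $\varphi_l''$ have distinct degrees below $J$. Finally $\mu_0=\mu_1=0$ for all $\delta$, so the $\mu_l$ and the $\langle v,\varphi_l\rangle$ are related by a unitriangular matrix.
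\end{proof}

\begin{lemma}\label{lem:rankone}
Suppose that a line of $m$ vortices has $A<M$ and critical zeros $p_1,\dots,p_n$. Let $J\ge2(m+n)+3$, and let $p_0$ be another zero, of stiffness $\varsigma$. Assume that $M/\varsigma$ is close enough to $J$, in terms of $J$ only, and let $u\in\R^n$. By grafting $J$ vortices at $p_0$ and changing the old circulations by $o(1)$, one obtains lines with $A<M$, for which the $p_j$ remain critical and $K(p_j,p_l)$ increases by $u_ju_l+o(1)$ for $j\neq l$.
\end{lemma}

\begin{proof}
Graft the line $(x_i',\Gamma_i')$ of Lemma~\ref{lem:hermite}. At $\e=0$, choose $\delta$ so that its top eigenvalue is $M/\varsigma$ and $\mu_2=\dots=\mu_{J-2}=0$. Then $M$ is a simple eigenvalue of the limiting matrix, and the other eigenvalues are smaller. Let $(\alpha,v)$ be the continuation of this eigenpair, and put $\mu_l=\sum_i\Gamma_i'v_i(x_i')^l$, summing over the new vortices.

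The map from the old circulations and $\delta$ to $\big((f'(p_j))_j,\alpha,\mu_2,\dots,\mu_{J-2}\big)$ is analytic in $\e$ and a submersion at $\e=0$. Put $\tau=\e^{J-3/2}$. Given constants $c_l$ and $C>0$, a change of size $o(1)$ in the parameters achieves
\[
f'(p_j)=M,\qquad \e^l\mu_l=\tau c_l\quad(2\le l\le J-2),\qquad \alpha=M-(C\e\tau)^2 .
\]
In particular $A<M$.

Consider the functional $T_\e\varphi=\tau^{-1}\sum_i\Gamma_i'v_i\,\varphi(p_0+\e x_i')$. It takes the value $c_l$ on $(x-p_0)^l$ for $2\le l\le J-2$, and it is $O(\e^{1/2})$ on functions vanishing to order $J-1$ at $p_0$. Let the superscript $\circ$ denote restriction to the old vortices. The eigenvalue equation reads
\[
(A^\circ-\alpha)v^\circ=\e^2\varsigma\sum_i\Gamma_i'v_i\,e^\circ_{p_0+\e x_i'}.
\]
Hence, for every function $\varphi$,
\begin{equation}\label{pairing}
\langle v,\varphi\rangle=\e^2\varsigma\tau\,T_\e\varphi^\sharp,\qquad
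\varphi^\sharp(x):=\varphi(x)+\langle\varphi^\circ,(A^\circ-\alpha)^{-1}e_x^\circ\rangle .
\end{equation}
As $\e\to0$, the functions $\varphi^\sharp$ for $\varphi=1$, $x$ and $(x-p_j)^{-2}$ converge smoothly near $p_0$ to
\[
\frac{g_0}{1-M},\qquad \frac{g_1}{2-M},\qquad -K(p_j,\cdot),\qquad\text{where } g_0=f'-M,\quad g_1=f+xg_0.
\]
Here $f$ and $K$ refer to the old line, and we used $A1=1$ and $Ax=2x$.

The vector $v$ is orthogonal to $1$ and $x$, so $T_\e1^\sharp=T_\e x^\sharp=0$. The Wronskian of $g_0,g_1$ at $p_0$ is $(\varsigma-M)(2\varsigma-M)\neq0$, so these two relations determine $T_\e1$ and $T_\e(x-p_0)$. Consequently $T_\e$ converges to a linear functional $T$ on $(J-2)$-jets at $p_0$ that annihilates $g_0$ and $g_1$. Every such functional arises from some choice of the $c_l$.

The jets of $g_0,g_1,K(p_1,\cdot),\dots,K(p_n,\cdot)$ are linearly independent. Indeed, a nontrivial combination is not identically zero, since only $K(p_j,\cdot)$ has a pole at $p_j$. It is a rational function whose numerator has degree at most $2(m+n)+1$, so it cannot vanish to order $J-1$. We may therefore arrange that $TK(p_j,\cdot)=-u_j$ for all $j$.

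We have $v^\circ=O(\e^2)$, so $\langle v,v\rangle/\e^2$ has a positive limit. Choose $C$ to be the limit of $\e\varsigma\langle v,v\rangle^{-1/2}$. By~\eqref{pairing}, the contribution of the top eigenvalue to $K(p_j,p_l)$ is
\[
\frac{\langle v,e_{p_j}\rangle\langle v,e_{p_l}\rangle}{\langle v,v\rangle(M-\alpha)}=u_ju_l+o(1).
\]
The remaining eigenvalues stay away from $M$. After conjugation by $\operatorname{diag}(\sqrt{\Gamma_j})$, the matrix tends to a block diagonal one, and the new entries of $e_{p_j}$ tend to zero. So the rest of $K(p_j,p_l)$ tends to its old value.
\end{proof}

\begin{lemma}\label{lem:kernel}
Fix $n$, and let $M=3\cdot2^q$ with $q$ a large integer. There are nonzero numbers $b_1,\dots,b_n$ with the following property. For every symmetric matrix $K^*$ there are lines with $A<M$ and critical zeros $p_1,\dots,p_n$, for which $f''(p_j)$ and $K(p_j,p_l)$, $j\ne l$, are as close as we wish to $b_j$ and $K^*_{jl}$.
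\end{lemma}

\begin{proof}
Start with one vortex and repeatedly graft single vortices. Each graft replaces a zero of stiffness $\varsigma$ by two zeros of stiffness close to $2\varsigma$, and adds an eigenvalue close to $\varsigma$. Graft at only one of the two new zeros until the stiffness is near $2^{q-n}$, and at both afterwards. With at most $q+2^n$ vortices we obtain one zero of stiffness near each of $2,4,\dots,2^{q-n}$, and $2^n$ zeros of stiffness near $2^q$. The errors can be made arbitrarily small.

At $n$ of the latter zeros graft pairs, with $u\in(1,2)$ chosen so that the stiffness in~\eqref{pair} is $3$. That stiffness has nonzero derivative in $u$, so a small adjustment gives critical zeros $p_1,\dots,p_n$. The eigenvalues are at most $2^{q+1}$, up to a small error, so $A<M$. Also $b_j:=f''(p_j)\neq0$, because the nearby pair lies to the left of $p_j$ and dominates $f''$.

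Off the diagonal, $K^*-(K(p_j,p_l))$ agrees with a positive definite matrix, hence with a sum of $n$ matrices $uu^T$. Apply Lemma~\ref{lem:rankone} $n$ times. At the $i$-th application use the zero of stiffness near $8^{n+1-i}$, and $J_i=M/8^{n+1-i}$. At that moment $m\le q+2^n+2n+J_i/7$, so the required inequality holds for large $q$.
\end{proof}

\medskip\noindent\textbf{Step 2: Weak vortices at the critical zeros.}
Put $r=2d+1$. Let $X$ be a vector field vanishing at the origin of some coordinates $(x,y)$. We say that $X$ \emph{reduces} to the $r$-jet $Y$ if two conditions hold:
\begin{itemize}
\item there is a polynomial map $\varphi$, with $\varphi(0)=0$, such that
\[
X(x,\varphi(x))=\big(Y(x),D\varphi(x)Y(x)\big)+O(|x|^{r+1});
\]
\item the eigenvalues of $DX(0)$ that do not come from $DY(0)$ have real parts less than $-r$ times the spectral radius of $DY(0)$.
\end{itemize}
The spectral gap makes the linearized equations for the coefficients of $\varphi$ uniquely solvable. So this is an open condition on the $r$-jet of $X$, and $\varphi,Y$ depend smoothly on that jet. A reduction of a reduction is a reduction.

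Fix $M$ and $\nu$. A family of $r$-jets $Y_\lambda$ is \emph{attainable} if, for every $\delta>0$, there are $\kappa>1/\delta$ and a family $X_\lambda$ of systems~\eqref{trap}, with nonzero circulations and with marked equilibria, such that $\kappa X_\lambda$ reduces to a family within $\delta$ of $Y_\lambda$. Uniform limits and reductions of attainable families are attainable.

Let $n$ and $M$ be as in Lemma~\ref{lem:kernel}. We claim that
\begin{equation}\label{net}
\dot x_j=d_j(\lambda)x_j+\sum_{l\ne j}K^*_{jl}\gamma_lx_l+b_jx_j^2,\qquad j=1,\dots,n,
\end{equation}
is attainable for all $K^*$, all nonzero $\gamma_l$ and all continuous $d_j$.

Take a line from Lemma~\ref{lem:kernel} and add vortices of circulations $\e\gamma_j$ at the $p_j$. The real equilibrium persists, with matrix $A_0+\e A_1+O(\e^2)$. The matrix $A_0$ is block triangular, with diagonal blocks $A$ and $M\cdot\mathrm{Id}$. Its left eigenvectors for the eigenvalue $M$ are
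\[
L_j(x)=x_j-\langle e_{p_j},(M-A)^{-1}x^\circ\rangle,
\]
where $x_j$ is the $j$-th weak coordinate. Column $l$ of $A_1$ has old entries $-\gamma_le_{p_l}$, and weak entries $-\gamma_l(p_j-p_l)^{-2}$ off the diagonal. So $L_j$ takes on it the value $\gamma_lK(p_j,p_l)$ for $j\ne l$. Since the zeros are critical, changing the old circulations by $O(\e)$ makes the value for $j=l$ equal to $d_j(\lambda)$.

At $\e=0$, the kernel of~\eqref{lin} consists of the displacements of the weak vortices with $y_j=-Mx_j/\nu$. The other eigenvalues have negative real parts, and the $L_j(x)$ are conserved. On this kernel the quadratic term of the field has no old component, and its $x_j$ component is $-f''(p_j)x_jy_j$. Now rescale all displacements by $\e$. The reduced field, to first order in $\e$, is obtained by applying the $L_j$ to the perturbation on the kernel. It is
\[
\dot x_j=\frac{\e M}{\nu}\Big(d_jx_j+\sum_{l\ne j}K(p_j,p_l)\gamma_lx_l+f''(p_j)x_j^2\Big)+O(\e^2).
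\]
This proves the claim.

\medskip\noindent\textbf{Step 3: Polynomial potentials.}
Call a family of germs $F_\lambda(x)=O(|x|^2)$ an \emph{attainable potential} if $\dot x_j=g_j\partial_jF_\lambda$ is attainable for every choice of nonzero constants $g_j$, of either sign. Let $E$ be symmetric and let $D_\lambda$ be diagonal. Then
\begin{equation}\label{basic}
F_\lambda=\tfrac12x^T(E+D_\lambda)x+\sum_{j=1}^n\beta_jx_j^3
\end{equation}
is an attainable potential. Indeed, if all $\beta_j\neq0$, replace $x_j$ by $m_jx_j$ in~\eqref{net}, with
\[
m_j=3g_j\beta_j/b_j,\qquad \gamma_j=1/(g_jm_j^2),\qquad K^*_{jl}=g_jm_jE_{jl}\,g_lm_l .
\]
Vanishing $\beta_j$ are obtained as limits.

Suppose that $F_\lambda(x,y)$ is an attainable potential, with $y\in\R$ and $\partial_y^2F_\lambda(0)\ne0$. Then its critical value in $y$ is an attainable potential too. To see this, give $y$ the constant $\pm1/\e$, with the sign opposite to that of $\partial_y^2F_\lambda(0)$. As $\e\to0$, the field reduces along a graph tending to $\{\partial_yF_\lambda=0\}$, and the reduced field tends to the one associated with the critical value. We call this \emph{eliminating} $y$.

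Every family of polynomials $F_\lambda=O(|x|^2)$ of bounded degree is obtained from a family~\eqref{basic} by eliminations. The auxiliary variables are introduced in three rounds.
\begin{enumerate}
\item A term $x_jx_l\,G(x)$, with $G$ a monomial of degree at least two, is the critical value of $yG+p(y-x_jx_l)$. Write $y=y_1+y_2$ and $p=y_1-y_2$; then $y_1,y_2$ can be eliminated in turn. Repeating this lowers the degree to three.
\item A family of cubic forms is a finite sum of cubes of linear forms $\ell_\lambda(x)$ that are continuous in $\lambda$. Each cube is obtained from $y^3+p(y-\ell_\lambda)+\frac12(y^2-\ell_\lambda^2)$ by eliminating first $y$ and then $p$. Now only the quadratic part depends on $\lambda$.
\item A family of quadratic forms is a fixed form plus a sum of terms $\frac12c(\lambda)\ell(x)^2$, with $c(\lambda)>0$ and $\ell$ fixed. Each such term is the critical value of $y\ell-y^2/(2c(\lambda))$.
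\end{enumerate}
The final number $n$ of variables depends only on the family. Thus $F_\lambda$ is an attainable potential for $M=3\cdot 2^q$, with $q$ large, and for every $\nu>0$.

\medskip\noindent\textbf{Step 4: Rotating modes and algebraic data.}
Fix rationally independent $\omega_1,\dots,\omega_k$. For real polynomials $h_j(I)$ of degree at most $d$, consider
\[
F=\tfrac12\re\sum_jZ_j^2\big(i\omega_j+h_j(I)\big).
\]
Give $\re Z_j$ the constant $1$ and $\im Z_j$ the constant $-1$. The resulting field is
\begin{equation}\label{rot}
\dot Z_j=2\frac{\partial F}{\partial Z_j}=Z_j(i\omega_j+h_j)+\tfrac12\bar Z_j\sum_l(Z_l^2+\bar Z_l^2)\frac{\partial h_l}{\partial I_j}.
\end{equation}
Its resonant part is $Z_j(i\omega_j+\mathcal Dh_j)$, where $\mathcal Dh_j=h_j+\frac12I_j\,\partial h_j/\partial I_j$. The operator $\mathcal D$ is diagonal on monomials and invertible. Let $h^*$ be the homogeneous solution of $\mathcal Dh^*_j=P_j/2$.

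By the Poincar\'e--Dulac procedure, every $r$-jet close to that of~\eqref{rot} at $h^*$ can be brought to the form $\dot Z_j=Z_jG_j(I)$, with $G_j$ a complex polynomial of degree at most $d$. The change of coordinates and $G$ can be chosen to depend smoothly on the jet. For~\eqref{rot} itself, the part of $\re G$ of degree $l$ is the corresponding part of $\mathcal Dh$, plus a function of the parts of $h$ of lower degree. So $h\mapsto\re G$ is a local diffeomorphism at $h^*$, and it sends $h^*$ to $P/2$.

Let $\lambda=h$ range over a small ball around $h^*$. Choose $M$ as in Step~3, and a stable spiral with a trap of this capacity (Proposition~\ref{prop:host}). The family~\eqref{rot} is attainable in this trap. The approximating equilibria are nondegenerate, so Lemma~\ref{lem:graft} applies. Since $\kappa$ is as large as we wish, the eigenvalues of the old spiral satisfy the gap condition. We obtain a family of spirals whose level fields, multiplied by a positive constant, reduce to jets uniformly close to~\eqref{rot}. By Brouwer's theorem, some member of the family has exactly $\re G=P/2$. Rescaling $Z$ removes the constant. Taking $W=y-\varphi(x)$, with $\varphi$ the graph of the reduction, gives~\eqref{nf}. We truncate the coordinate changes to polynomials.

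It remains to make the data algebraic. The derivatives of $H$ are rational functions of the circulations and the shape. Hence so are the Taylor coefficients of the level field in the affine chart. Once $N$ is fixed, the conclusion is therefore a finite system of polynomial equations and inequalities over $\mathbb Q$. Its unknowns are the circulations, the shape, and the coefficients of the coordinates, of the $\Omega_j$ and of $B$. We have found a real solution. By the Tarski--Seidenberg transfer principle~\cite[Chapter 5]{BCR} there is a real algebraic one. This proves Theorem~\ref{thm:jet}.\qed

\section{Turing machines and counters}\label{S:Turing}

We use Minsky's counter machines~\cite{Mi}. A configuration is a vector $c\in\N^m$. Its first entry is a state in $\{0,\dots,Q\}$, with $0$ the halting state, and the other entries are counters. One step is $c\mapsto c+\Delta(c)$, where $\Delta(c)$ depends only on the state and on which counters vanish. We set $\Delta(c)=0$ in the halting state.

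Fix a universal counter machine. From a Turing machine $T$ and a finite input one can compute a configuration $c^0$, not in the halting state, whose orbit $c^0,c^1,\dots$ reaches the halting state if and only if $T$ halts. The definition of Turing completeness in~\cite{CMPP} also prescribes a finite part of the output. As shown there, this reduces to plain halting by modifying $T$.

Let $\vartheta(x)=(3x-1)_+-(3x-2)_+$. If $v\in\R^m$ is within $1/3$ of $c$, then $\vartheta(v_l-j)$ equals $1$ when $c_l>j$ and $0$ otherwise, for every integer $j$. So there is a polynomial $\widehat\Delta$, with integer coefficients, in finitely many of the quantities $\vartheta(v_l-j)$, which equals $\Delta(c)$ for all such $v$. Likewise $1-\vartheta(v_1)$ is the indicator of the halting state.

\section{A homogeneous vector field that is Turing complete}\label{S:poly}

We now choose the polynomials $P_j$. Their flow must withstand the error terms in~\eqref{nf}, as well as small errors in all the initial values.

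\subsection{A machine that corrects its errors}
The unknowns are $\eta>0$, a clock $\xi\in\R^2$, two registers $u,v\in\R^m$, and one number $b_i$ for each affine function $\ell_i$ in a finite list. The list consists of $\pm\xi_2$ and of the functions whose positive parts occur in $\widehat\Delta$ and in $\vartheta(v_1)$. We write $b_\pm$ for the unknowns attached to $\pm\xi_2$. We write $\widehat\Delta(b)$ and $\chi$ for $\widehat\Delta$ and $1-\vartheta(v_1)$ with each $(\ell_i)_+$ replaced by $b_i$. With $\kappa=1/\eta$ and time $\tau$, the equations are
\begin{equation}\label{machine}
\begin{gathered}
\eta'=-\eta,\qquad \xi_1'=-\xi_2,\qquad \xi_2'=\xi_1,\qquad b_i'=\kappa^3+\kappa^9b_i(\ell_i-b_i),\\
u'=\kappa b_+\big(v+\widehat\Delta(b)-u\big),\qquad v'=\kappa b_-(u-v).
\end{gathered}
\end{equation}
The admissible initial values form the open set
\begin{equation}\label{init}
0<\eta<\eta_*,\quad \eta|c^0|<1,\quad |\xi-(0,1)|,\,|u-c^0|,\,|v-c^0|<\eta,\quad 0<b_i-(\ell_i)_+<2\eta^3 .
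\end{equation}
The small constant $\eta_*$ and all implicit constants are independent of $c^0$.

\begin{lemma}\label{lem:machine}
Suppose that a curve satisfies~\eqref{init} at $\tau=0$ and solves~\eqref{machine} with an error at most $\eta^2$ in each equation. Then $0\le b_i-(\ell_i)_+\le2\eta^3$ at all times. The sign of $\xi_2$ divides time into alternating phases of length between $1$ and $4$, and for $n\geq0$:
\begin{enumerate}
\item in the $(n+1)$-th positive phase, $v=c^n+O(\eta(0))$;
\item in the next negative phase, $v$ stays within $O(\eta(0))$ of the segment $[c^n,c^{n+1}]$, and after a time $O(\eta^{1/2})$ it stays within $1/4$ of $c^{n+1}$.
\end{enumerate}
Moreover $|u-v|=O(1)$.
\end{lemma}

\begin{proof}
We have $\eta\asymp\eta(0)e^{-\tau}$, and the clock is a harmonic oscillator with small integrable errors. This gives the statement about phases.

Assume as a bootstrap hypothesis that $|u-v|$ is bounded by a large constant. Then $\ell_i'=O(\kappa)$. When $b_i=(\ell_i)_+$ we have $b_i'\ge\kappa^3-1$, and when $b_i=(\ell_i)_++2\eta^3$ we have $b_i'\le-3\kappa^3+1$. So $b_i$ stays between these barriers. Consequently
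\[
u'=\kappa(\xi_2)_+\big(v+\widehat\Delta-u\big)+O(\eta^2),\qquad v'=\kappa(-\xi_2)_+(u-v)+O(\eta^2),
\]
where $\widehat\Delta$ is now the bounded function of $v$ from Section~\ref{S:Turing}.

In a positive phase $v$ moves by $O(\eta^2)$. If it starts near $c^n$, then $\widehat\Delta=\Delta(c^n)$ throughout. The vector $u-v-\Delta(c^n)$ is contracted by a factor $\exp(-\kappa/C)$, so it ends with size $O(\eta^2)$. In the negative phase $u$ moves by $O(\eta^2)$. After a time $\tau'$ in that phase, $v-u$ has been multiplied by a positive factor at most $\exp(-\kappa\tau'^2/C)$, up to an error $O(\eta^2)$. A full cycle therefore adds $\Delta(c^n)+O(\eta^2)$ to $v$. These errors form a geometric series, which proves (1) and (2) by induction and improves the bound on $|u-v|$.
\end{proof}

\subsection{Computing while converging to an equilibrium}
Let $Y=(Y_1,\dots,Y_{k-1})$ list $\eta$, $\xi$, the two unknowns $b_i$ that occur in $\chi$, and $\eta$ times each remaining unknown. Then $\chi$ is affine in $Y$. In Lemma~\ref{lem:machine} the state $v_1$ is bounded and the counters grow at most linearly. So $|Y_j|\le L-2$ for an integer $L$ independent of $c^0$.

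In the variables $Y$, the right side of~\eqref{machine} is polynomial in $Y$ and $1/\eta$. Choose a large integer $D$ and a new time $\sigma$ with $d\tau=\eta^Dd\sigma$. The system becomes $dY/d\sigma=\eta^2G(Y)$, with $G$ an integer polynomial. Put
\[
\rho=I_k,\qquad Y_j=I_j/\rho-L,\qquad \Pi=\prod_{j<k}(Y_j+L),
\]
and define
\begin{equation}\label{P}
P_k=\rho^d\,\Pi\,(4\chi-1),\qquad P_j=P_k+\rho^d\,\Pi\,\frac{\eta^2G_j(Y)}{Y_j+L}\quad(j<k).
\end{equation}
For large $d$ these are homogeneous polynomials of degree $d$ in $I$, with integer coefficients. Fix the spiral that Theorem~\ref{thm:jet} associates with them.

\begin{prop}\label{prop:compute}
There is $\rho_*>0$ with the following property. Given $c^0$ and a rational $\delta'>0$, one can compute a rational $\e_0>0$ and a nonempty open set $O$, defined by polynomial inequalities in $(Z,W)$ with rational coefficients. Let $\gamma:[0,s_*)\to\{I_k<\rho_*\}$ start in $O$ and solve~\eqref{nf} with an error at most $\e_0e^{-as/2}$. Then:
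\begin{enumerate}
\item if the machine does not halt, $|\gamma|<\delta'$ at all times, and $\gamma\to0$ if $s_*=\infty$;
\item if the machine halts, $s_*<\infty$.
\end{enumerate}
Until halting, the variables $Y$ along $\gamma$ follow the computation as in Lemma~\ref{lem:machine}.
\end{prop}

\begin{proof}
Choose a small rational $\eta_1$, depending on $c^0$ and $\delta'$. Define $O$ by~\eqref{init} together with
\[
\eta_1/2<\eta<\eta_1,\qquad \tfrac12\eta^{2D+12}<\rho<\eta^{2D+12},\qquad |W|<\rho^{d+1}.
\]
Let $\e_0$ be a lower bound for $\rho^{d+1}$ on $O$.

As long as $|Y_j|\le L-1$ we have $I_j\asymp\rho$, and we claim that
\[
|W|\le C\rho^{d+1},\qquad \e_0e^{-as/2}\le\rho^{d+1}.
\]
Indeed, these inequalities imply $(\log\rho)'=O(\rho_*^d)$. For small $\rho_*$ this rate is much slower than $a$ and than the contraction rate of $B$, so both inequalities persist. It follows that $I_j'/I_j=P_j+O(\rho^{d+1/2})$. In the time $d\sigma=\rho^d\,\Pi\,ds$, formula~\eqref{P} gives
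\begin{equation}\label{blow}
\frac{dY}{d\sigma}=\eta^2G(Y)+O(\rho^{1/2}),\qquad \frac{d\log\rho}{d\sigma}=4\chi-1+O(\rho^{1/2}).
\end{equation}
If $s_*=\infty$ then $\sigma\to\infty$, since a bounded $\sigma$ would keep $\rho$ bounded below.

Let $\Lambda=\log(\eta^{D+5}/\rho^{1/2})$, which is positive at the start. While $\Lambda>0$, the errors in~\eqref{blow} produce errors $O(\eta^{-D-2}\rho^{1/2})=O(\eta^3)$ in~\eqref{machine}. So Lemma~\ref{lem:machine} applies, and
\[
\frac{d\Lambda}{d\sigma}=\frac{1-4\chi}2+O(\eta).
\]
Until the negative phase in which the machine enters the halting state, we have $v_1\geq2/3$ and $\chi=O(\eta^3)$. During this time $\Lambda$ increases and $\rho$ decreases exponentially in $\sigma$. If the machine never halts, this goes on forever, and (1) follows for small $\eta_1$.

Suppose that the machine halts and that $s_*=\infty$. In the positive phase that precedes halting, $\Lambda$ gains at least $\eta^{-D}/C$. By Lemma~\ref{lem:machine}(2), $\chi$ then rises to $1+O(\eta^3)$ in a $\sigma$-time $O(\eta^{-D+1/2})$, so $\Lambda$ is still positive when this is complete. From then on $\Lambda$ decreases. It reaches $0$ at some time $\sigma_2$, at which $\chi$ is still close to $1$. Write $\eta_2=\eta(\sigma_2)$, so that $\rho(\sigma_2)=\eta_2^{2D+10}$.

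After $\sigma_2$, as long as $\chi\ge1/2$ and $|Y_j|\le L-1$, we have $d\log\rho/d\sigma\ge1/2$. This lasts for a $\sigma$-time at most $O(\log(1/\eta_2))$, because $\rho<\rho_*$. Also $\int_{\sigma_2}\rho^{1/2}d\sigma\le4\rho^{1/2}$. By~\eqref{blow} and a continuity argument, $|\eta|\le2\eta_2+C\rho^{1/2}$, and $Y$ moves in total by
\[
O\big(\eta_2^2\log(1/\eta_2)+\rho_*^{1/2}\big).
\]
This is small, so the conditions on $\chi$ and $Y$ cannot fail. Hence $\rho$ reaches $\rho_*$, a contradiction.
\end{proof}

\section{Turing completeness of vortex flows}

\subsection{Point vortices}
We can now prove the main result.

\begin{theorem}\label{thm:main}
There exist an integer $N$, nonzero real algebraic circulations $\Gamma_1,\dots,\Gamma_N$, a self-similarly expanding shape $\zeta^*$ with algebraic coordinates, and a rational $\delta>0$, with the following property. Given a Turing machine $T$ and a finite input, one can compute a box $\mathcal B\subset\R^{2N-4}$, with rational vertices, which meets the level $\{H=H(\zeta^*)\}$ in a disk of dimension $2N-5$. For every solution of~\eqref{pv} whose initial shape lies in this disk:
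\begin{enumerate}
\item if $T$ halts, then $|\zeta(t)-\zeta^*|>\delta$ for some $t>0$;
\item if $T$ does not halt, the solution is defined for all $t\geq0$, satisfies $|\zeta(t)-\zeta^*|<\delta$, and $\zeta(t)\to\zeta^*$.
\end{enumerate}
The successive configurations of a universal counter machine are read, up to halting, by rounding fixed rational functions of the shape. In particular, no algorithm decides from $\mathcal B$ which alternative occurs.
\end{theorem}

\begin{proof}
Take the spiral of Section~\ref{S:poly}. Let $\mathcal N$ be the closed ball of radius $\delta$ around $\zeta^*$. Choose $\delta$ so small that, on $\mathcal N$, the vortices are distinct, $\re c>3a/4$, the derivative of $H$ in the last coordinate does not vanish, $(Z,W)$ together with $H$ are coordinates, and $I_k<\rho_*$. Here $(Z,W)$ are regarded as functions of all the coordinates but the last.

Apply Proposition~\ref{prop:compute} to the configuration $c^0$ that encodes $T$ and its input, with a fixed $\delta'$ much smaller than $\delta$. In the affine chart, $O$ is a nonempty open set defined by inequalities with algebraic coefficients. By Tarski's algorithm we can find a closed rational box $\mathcal B'$ with nonempty interior inside it. Let $\mathcal B$ be the product of $\mathcal B'$ with a fixed rational interval, of length about $\delta$, centered near the last coordinate of $\zeta^*$. Then $\mathcal B\subset\mathcal N$, and the energy level crosses $\mathcal B$ as a graph over $\mathcal B'$.

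While the shape stays in $\mathcal N$, the size $|h|^2$ grows linearly in $t$, so $s\to\infty$ exactly when $t\to\infty$. Both alternatives now follow from Proposition~\ref{prop:compute}, with zero error. The register $v$ is a rational function of $I$, and hence of the shape.
\end{proof}

\begin{Remark}
The box is computed from the input alone, without running the machine, and the remaining data are finitely many algebraic numbers. So no part of the computation is stored in advance. The price is efficiency. We have not estimated $N$, and our time changes make the physical time triply exponential in the number of steps. The restriction to one energy level is essential to the proof, because a change of energy unfolds the degenerate equilibrium.
\end{Remark}

\subsection{Solutions of the Euler equations}
Fix bounded, compactly supported functions $\phi_1,\dots,\phi_N$, each of one sign, with $\int\phi_j=\Gamma_j$ and $\int z\phi_j=0$. They may be smooth and are otherwise arbitrary. For a shape $\zeta$ and a large $R_0$, consider the solution of~\eqref{euler} with datum
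\begin{equation}\label{datum}
\omega(0,z)=\sum_{j=1}^N\phi_j(z-R_0\zeta_j).
\end{equation}
It is a sum of transported pieces $\omega_j(t)$, with centroids $z_j(t)$. Let $\zeta(t)$ be the shape of the centroids and $R(t)=|z_2-z_1|/2$. We say that the solution \emph{follows the spiral} if
\begin{equation}\label{follow}
|\zeta(t)-\zeta^*|\le\delta\quad\text{and}\quad|H(\zeta(t))-H(\zeta^*)|\le1/R(t)\qquad\text{for all }t\ge0.
\end{equation}

\begin{theorem}\label{thm:euler}
Given $T$ and an input, let $\mathcal B$ be the box of Theorem~\ref{thm:main}. One can compute an integer $R_0$ such that:
\begin{enumerate}
\item if $T$ halts, no solution~\eqref{datum} with $\zeta\in\mathcal B$ follows the spiral;
\item if $T$ does not halt, every segment that crosses $\mathcal B$ parallel to the last axis contains a shape whose solution follows the spiral, carries out the computation, and satisfies $\zeta(t)\to\zeta^*$.
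\end{enumerate}
Hence it is undecidable whether the family~\eqref{datum}, specified by a rational box and an integer, contains a solution that follows the spiral. The integer $R_0$ depends on the $\phi_j$ only through bounds on their size and supports.
\end{theorem}

We need the blobs to remain concentrated for all time.

\begin{lemma}\label{lem:confine}
If $R_0$ is large, then as long as $\zeta(t)\in\mathcal N$, each $\omega_j$ is supported within $2R^{3/4}$ of $z_j$, and $\dot z_j=V_j(z)+O(R^{-5/2})$.
\end{lemma}

\begin{proof}
For a given blob, use the coordinate $z$ centered at $z_j$, and put
\[
d\mu=|\omega_j|\,dA,\qquad m_p=\int|z|^pd\mu,\qquad S=-i\sum_{l\ne j}\frac{\Gamma_l}{(\bar z_j-\bar z_l)^2}.
\]
Define the corrected powers
\[
F_n=|z|^{2n}\Big(1+\frac n{\Gamma_j}\im(S\bar z^2)\Big).
\]
We show that, for all the blobs,
\begin{equation}\label{boot}
\int F_1\,d\mu\le R^{1/2},\qquad \int F_{36}\,d\mu\le R^{48},\qquad F_1\le R^{3/2}\ \text{ on }\operatorname{supp}\mu.
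\end{equation}
These inequalities are strict at $t=0$. While they hold, $S=O(R^{-2})$ and, by continuity, $F_n=|z|^{2n}(1+O(R^{-1/2}))$ on the support. So $m_2\lesssim R^{1/2}$, and $m_p\lesssim R^{2p/3}$ for $p\le72$.

Expanding the interaction about the centroids gives $\dot z_j=V_j+O(R^{-5/2})$. Hence $dR^2/dt\geq a$ and $\dot S=O(R^{-4})$. The right sides of~\eqref{boot} therefore grow at rates at least comparable to $R^{-3/2}$, $R^{46}$ and $R^{-1/2}$. It suffices to show that the left sides grow more slowly at a first time of equality.

Let $\mathcal K(z)=i/\bar z$. A particle of the blob moves relative to the centroid with velocity
\[
\Gamma_j\mathcal K(z)+\tilde u(z)+S\bar z+O\big(R^{-3}(|z|^2+R^{1/2})\big),\qquad
\tilde u(z)=\int\big(\mathcal K(z-z')-\mathcal K(z)\big)\omega_j(z')\,dA(z').
\]
The strain $S\bar z$ changes $|z|^{2n}$ at the rate $2n|z|^{2n-2}\re(S\bar z^2)$. The rotation $\Gamma_j\mathcal K$ changes the correction in $F_n$ at exactly the opposite rate. Thus, along the particle,
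\begin{equation}\label{dF}
\frac{dF_n}{dt}=\nabla F_n\cdot\tilde u+O\big(R^{-9/4}|z|^{2n}+R^{-5/2}|z|^{2n-1}\big).
\end{equation}

For a fixed homogeneous polynomial $g$ of degree $p$, we claim that
\begin{equation}\label{sym}
\Big|\int\nabla g\cdot\tilde u\,d\mu\Big|\lesssim
\begin{cases}0,&g=|z|^2,\\ m_1^2,&p=4,\\ m_{p-4}\,m_2,&p\ge6.\end{cases}
\end{equation}
To see this, symmetrize the kernel $\nabla g(z)\cdot(\mathcal K(z-z')-\mathcal K(z))$ in $z,z'$. When $p\ge6$, first add $\nabla g(z)\cdot D\mathcal K(z)z'$, whose integral in $z'$ is zero. For $g=|z|^2$ the result vanishes. In the other cases, for comparable $|z|$ and $|z'|$ the singular terms combine into $(\nabla g(z)-\nabla g(z'))\cdot\mathcal K(z-z')=O(|z|^{p-2})$. For $|z'|\le|z|/2$, Taylor expansion bounds the symmetrized kernel by $|z||z'|$ if $p=4$, and by $|z|^{p-4}|z'|^2$ if $p\geq6$. This proves~\eqref{sym}.

Next we use the conserved energy. The interaction between different blobs is $2H(\zeta)+O(1)$, which is bounded because the circulations are balanced. Each self-energy $\iint\log|z-z'|\,d\mu\,d\mu$ is bounded below, since $\omega_j$ is bounded. So each is bounded above as well, and $\iint\log_+|z-z'|\,d\mu\,d\mu=O(1)$. Splitting at $|z-z'|=R^{1/8}$ and using the Cauchy--Schwarz inequality,
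\[
m_1\lesssim\iint|z-z'|\,d\mu\,d\mu\lesssim R^{1/8}+(m_2/\log R)^{1/2}.
\]
Hence $m_1^2=o(R^{1/2})$. Now~\eqref{dF} and~\eqref{sym} give
\[
\frac d{dt}\int F_1\,d\mu\lesssim R^{-2}m_1^2+R^{-7/4}=o(R^{-3/2}),\qquad
\frac d{dt}\int F_{36}\,d\mu\lesssim m_{68}m_2+R^{48-9/4}=o(R^{46}).
\]

Finally, consider a particle with $F_1=R^{3/2}$, so that $|z|\asymp R^{3/4}$. The mass in $\{|z'|>|z|/2\}$ is $O(R^{48-54})$. As the vorticity is bounded, this mass induces a velocity $O(R^{-3})$. The rest of $\tilde u(z)$ is $O(m_2|z|^{-3})=O(R^{-7/4})$, because the centroid is at the origin. By~\eqref{dF}, $dF_1/dt=O(R^{-3/4})=o(R^{-1/2})$. So none of the inequalities~\eqref{boot} can fail.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
By Lemma~\ref{lem:confine}, while $\zeta\in\mathcal N$ the shape solves~\eqref{shape} with an error $O(R^{-3/2})$. Therefore
\[
\frac{d\log R}{ds}\ge\frac a2,\qquad \frac{dH}{ds}=O(R^{-3/2}).
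\]
As long as both inequalities in~\eqref{follow} hold, the coordinates $(Z,W)$ solve~\eqref{nf} with an error $O(1/R)=O(R_0^{-1}e^{-as/2})$. Take $R_0$ to be an integer larger than a fixed multiple of $1/\e_0$. Then Proposition~\ref{prop:compute} applies, and (1) follows.

Suppose that $T$ does not halt. By Proposition~\ref{prop:compute}, the shape cannot reach the boundary of $\mathcal N$ while $\mathcal E:=R\,(H-H(\zeta^*))$ lies in $[-1,1]$. When $|\mathcal E|=1$,
\[
\frac{d|\mathcal E|}{ds}\ge\frac a2-O(R^{-1/2})>0,
\]
so every exit from $[-1,1]$ is transversal. On a segment as in (2), the initial shapes with $|\mathcal E|\le1$ form an interval, at whose endpoints $\mathcal E=\pm1$. By continuous dependence on the datum, the shapes that exit through $1$ and those that exit through $-1$ form disjoint, nonempty, relatively open subsets of this interval. By connectedness some shape never exits. Its solution follows the spiral, and Proposition~\ref{prop:compute} gives the remaining assertions.
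\end{proof}

\subsection{Final remark: energy and viscosity}
Balanced circulations have nonzero sum. The flows of Theorem~\ref{thm:euler} therefore have compactly supported vorticity and bounded velocity, but their kinetic energy diverges logarithmically at infinity, as it does for a single vortex. The construction also needs an ideal fluid. With any positive viscosity, a solution with integrable vorticity converges in self-similar variables to the Lamb--Oseen vortex~\cite{GW}, so the blobs eventually merge. We do not know whether a finitely described machine of this kind exists for the unforced Navier--Stokes equations in three dimensions.

\end{document}
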